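\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem*{thm*}{Theorem}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ch}{\mathcal H}
\newcommand{\cg}{\mathcal G}
\newcommand{\co}{\mathcal O}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\mesh}{\operatorname{mesh}}
\newcommand{\supp}{\operatorname{supp}}

\title{$\cc^0$ symplectic flexibility in codimension three}
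\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Buhovsky and Opshtein showed that a symplectic homeomorphism can squeeze a symplectic polydisc of codimension $4$, but not one of codimension $2$. We show that flexibility begins in codimension $3$, and that it goes far beyond squeezing: two isotopic, nowhere coisotropic embeddings of a compact manifold in codimension at least $3$ always differ by a Hamiltonian homeomorphism. The same holds for generic embeddings, and for real analytic ones which contain no Lagrangian disc. As a consequence, we settle the relative Eliashberg-Gromov problem for every smooth submanifold. The proofs rest on an approximate $h$-principle for nowhere dense subsets of codimension $2$ symplectic submanifolds.
\end{abstract}

\section{Introduction}

By the theorem of Eliashberg and Gromov, a symplectic homeomorphism which happens to be a diffeomorphism preserves the symplectic form. Buhovsky and Opshtein discovered that this can fail along a submanifold.

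\begin{thm*}[{\cite[Theorem 1]{BO16}}]
Let $n\geqslant m+2$ and let $Q\subset \C^m\times\{0\}\subset\C^n$ be the standard polydisc. Every neighbourhood of $Q$ supports a symplectic homeomorphism which restricts to $\frac12\id$ on $Q$.
\end{thm*}

Building on the coisotropic rigidity of Humili\`ere, Leclercq and Seyfaddini \cite{HLS15}, they also found two situations where nothing of the sort occurs. We refer to the next statement as the {\it rigidity theorem}.

\begin{thm*}[{\cite[\S 1.2]{BO16}}]
Let $h:(M,\om)\to(M',\om')$ be a symplectic homeomorphism whose restriction to a submanifold $X$ is a smooth embedding. If $X$ is coisotropic, or has codimension at most $2$, then $h_{|X}^*\om'=\om_{|X}$.
\end{thm*}

Two questions lie between these results. The second one is \cite[Question 3]{BO16}.

\begin{question}\label{q:which}
Which embeddings of a given submanifold $X\subset M$ into $M$ extend to symplectic homeomorphisms?
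\end{question}

\begin{question}\label{q:EG}
For which submanifolds $X$ does the conclusion of the rigidity theorem hold?
\end{question}

The flexibility results known so far come from quantitative $h$-principles for objects of small dimension: symplectic $2$-discs \cite{BO16}, curves \cite{BHS18}, and subcritical isotropic discs \cite{BO22} (see \cite{St22,St24} for contact analogues). In particular, \cite{BO22} constructs a symplectic homeomorphism of $\C^3$ which maps a symplectic disc onto an isotropic one. Examples of larger dimension are obtained from these by taking products. To our knowledge, question \ref{q:EG} has remained open in codimension $3$.

\subsection{Main results}

Throughout, $(M,\om)$ has dimension $2n\geqslant4$, and a {\it symplectic hypersurface} is a symplectic submanifold of real codimension $2$, not necessarily closed as a subset.

\begin{defn*}
A subset of $M$ is {\rm thin} if it is contained in a countable union of compact sets, each of which is a nowhere dense subset of some symplectic hypersurface.
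\end{defn*}

For instance, a submanifold of codimension at least $3$ is thin if it is {\it nowhere coisotropic}, that is, if none of its tangent spaces is coisotropic (lemma \ref{le:type}). Our main theorem says that on thin sets, Hamiltonian homeomorphisms can do whatever an isotopy can do.

\begin{thm}\label{thm:main}
Let $K\subset M$ be closed, and let $(g_t)$ be a smooth isotopy of $M$ with compact support in an open set $U$. If $K$ and $g_1(K)$ are thin, there is a Hamiltonian homeomorphism $h$ with compact support in $U$ such that
$$h_{|K}=g_{1|K}.$$
Its Hamiltonian can be taken arbitrarily $\cc^0$-small. For $n\geqslant3$, the same is true when $(g_t)$ is only an isotopy of homeomorphisms.
\end{thm}

Nothing is asked of the intermediate sets $g_t(K)$, and there is no condition on areas, actions or framings. Here are three special cases. The first one contains \cite[Theorem 1]{BO16}, and the second one contains \cite[Theorem 2]{BO22}.

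\begin{cor}\label{cor:examples}
\begin{itemize}
\item[(i)] Let $Q\subset\C^{n-2}\times\R\times\{0\}\subset\C^n$ be compact and star-shaped with respect to $0$. Every neighbourhood of $Q$ supports a Hamiltonian homeomorphism equal to $\frac12\id$ on $Q$.
\item[(ii)] If $M$ is connected and $k\leqslant 2n-3$, any two nowhere coisotropic embeddings $u_0,u_1$ of the closed $k$-disc satisfy $u_1=h\circ u_0$ for some Hamiltonian homeomorphism $h$.
\item[(iii)] Let $n\geqslant3$, and let $X$ be a nowhere coisotropic submanifold without boundary, of codimension at least $3$. The time-one map of any compactly supported isotopy of homeomorphisms of $X$ extends to a Hamiltonian homeomorphism of $M$.
\end{itemize}
\end{cor}

By the rigidity theorem, codimension $3$ is optimal in these statements, and nowhere density cannot be dropped from the definition of thin sets. Theorem \ref{thm:main} is obtained by iterating the following approximation result. In it, $\cd(U)$ is the group of time-one maps of smooth isotopies with compact support in $U$, and $\|\cdot\|$ is a norm on this group which dominates the $\cc^0$-distance to the identity (see \S\ref{sec:notation}).

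\begin{thm}[Approximate $h$-principle]\label{thm:approx}
Let $U$ be open and $K$ closed, with $K\cap U$ thin. For every $\eps>0$, every $g\in\cd(U)$ can be written $g=f\circ\phi\circ k$, where $\|f\|<\eps$, $k\in\cd(U\setminus K)$, and $\phi$ is generated by a smooth Hamiltonian with compact support in $U$, bounded by $\eps$.
\end{thm}

The idea is the following. Using the normal plane of a symplectic hypersurface $N$, one can approximate on $N$, by Hamiltonian diffeomorphisms, any isotopy which keeps $N$ symplectic. A general isotopy does so only for a short time. However, if $K$ is nowhere dense in $N$, a small motion puts $K$ in a new hypersurface which is nearly complex along $K$, and one can start again.

Several ingredients are borrowed. The product Hamiltonians of lemma \ref{le:tangent} are those of the lifting step in symplectic folding \cite{LM95}. Holonomic approximation plays the same role as in Gromov's $h$-principle for codimension $2$ embeddings of open symplectic manifolds, as presented in \cite[\S12.1]{EM02}. The bound on the Hamiltonian is an adaptation of Usher's rigid locus argument \cite{Us14}. The homeomorphism is an infinite composition as in \cite{BO16}, organized here in the back-and-forth manner familiar from \cite{OU41}.

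We next turn to submanifolds which may have coisotropic tangent spaces.

\begin{thm}\label{thm:generic}
Let $X$ be a compact manifold, possibly with boundary, with $\dim X\leqslant2n-3$. There is a $\cc^\infty$-open and dense set of embeddings $X\to M$, containing the nowhere coisotropic ones, whose elements have thin images. Any two isotopic embeddings in this set differ by a Hamiltonian homeomorphism.
\end{thm}

Call a compact submanifold $X\subset M$, possibly with boundary, {\it $\cc^0$-flexible} if the embeddings $X\to M$ which extend to symplectic homeomorphisms of $M$ are $\cc^\infty$-dense in the isotopy class of the inclusion.

\begin{thm}\label{thm:criterion}
Let $X\subset M$ be a compact submanifold. Assume either that $\om_{|X}$ has constant rank, or that $(M,\om)$, $X$ and $\partial X$ are real analytic. Then $X$ is $\cc^0$-flexible if and only if it has codimension at least $3$ and contains no Lagrangian disc. In this case $X$ is thin.
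\end{thm}

This criterion is false for general smooth submanifolds, see proposition \ref{prop:example}.

\subsection{The relative Eliashberg-Gromov problem}

In \cite{BO16}, question \ref{q:EG} is studied for submanifolds of dimension $k$ on which the kernel of $\om$ has constant dimension $r$. The results of \cite{BO16,BO22} cover all pairs $(k,r)$ except $(2n-3,1)$, for which \cite{BO16} makes no conjecture. Corollary \ref{cor:examples} shows that this case is flexible. In fact no assumption on the rank is needed.

\begin{thm}\label{thm:EG}
Let $X\subset M$ be a smooth submanifold without boundary. The following are equivalent:
\begin{itemize}
\item[(i)] every symplectic homeomorphism $h:M\to M'$ which restricts to a smooth embedding of $X$ satisfies $h_{|X}^*\om'=\om_{|X}$;
\item[(ii)] $X$ is coisotropic, or has codimension at most $2$, or has dimension at most $1$.
\end{itemize}
\end{thm}

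\subsection{Further questions}

We do not have a criterion of $\cc^0$-flexibility valid for all smooth submanifolds. In view of \cite{Us14} and lemma \ref{le:energy}, the following is a natural candidate.

\begin{question}
Let $X$ be compact, of codimension at least $3$. Is $X$ $\cc^0$-flexible exactly when $\Ham(U\setminus X)$ is dense in $\Ham(U)$ for Hofer's metric, for every open set $U$?
\end{question}

We also do not know whether the last assertion of theorem \ref{thm:main} holds for $n=2$.

\subsection{Organization of the paper}

In section \ref{sec:flex} we deduce theorem \ref{thm:main} from theorem \ref{thm:approx}, which is proved in section \ref{sec:approx}. Section \ref{sec:sub} contains the proofs of theorems \ref{thm:generic} and \ref{thm:criterion}, and section \ref{sec:EG} that of theorem \ref{thm:EG}. The facts on fragmentation which involve no symplectic geometry are gathered in appendix \ref{sec:app}.

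\subsection{Notations and conventions}\label{sec:notation}

The manifold $M$ has no boundary. We may assume it connected, and we fix a Riemannian distance $d$ on it. For maps, $d$ is the uniform distance. Isotopies are parametrized by $[0,1]$ and start at the identity.

As in \cite{BO16}, a homeomorphism is {\it symplectic} if it is the limit, uniformly on compact sets, of symplectic embeddings of open sets which exhaust $M$. Following \cite{OM07}, an isotopy of homeomorphisms $(h_t)$ is a {\it continuous Hamiltonian isotopy} with compact support in $U$, generated by $H$, if there are smooth Hamiltonians $H_j$, supported in a fixed compact subset of $U$, such that $H_j\to H$ and $\phi^t_{H_j}\to h_t$ uniformly on $[0,1]\times M$. Then $h_1$ is a {\it Hamiltonian homeomorphism}. It is in particular symplectic.

For $U\subset M$ open and $Z\subset M$ closed, we consider the following groups of time-one maps.

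\smallskip
\noindent$\bullet$ $\Ham(U)$: of the flows of smooth Hamiltonians with compact support in $U$.

\noindent$\bullet$ $\cd_Z(U)$: of the smooth isotopies with compact support in $U$ which fix $Z$ pointwise. Thus $\cd(U)=\cd_\emptyset(U)$.

\noindent$\bullet$ $\ch(U)$: of the isotopies of homeomorphisms with compact support in $U$.
\smallskip

The {\it mesh} of an open set is the supremum of the diameters of its connected components. For $\cg=\cd_Z$ or $\ch$, and $g\in\cg(U)$, we put
$$
\|g\|:=\inf\Big\{\sum_{i=1}^m\mesh V_i\ \Big|\ g=\gamma_m\cdots\gamma_1,\ \ \gamma_i\in\cg(V_i),\ \ V_i\subset U\text{ open}\Big\}.
$$
This quantity is symmetric and subadditive. An isotopy supported in $V$ preserves each component of $V$, so $d(g,\id)\leqslant\|g\|$. The norm depends on the group in which it is computed, but it can only decrease along the inclusions
$$
\cg(V)\subset\cg(U)\quad (V\subset U),\qquad \cd(U\setminus Z)\subset\cd_Z(U)\subset\cd(U)\subset\ch(U).
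$$
In $\cd_Z(U)$ we have $\|fgf^{-1}\|\leqslant \mathrm{Lip}(f)\|g\|$. Hence the distance $\|fg^{-1}\|$ makes $\cd_Z(U)$ a topological group. Limits and closures in $\cd_Z(U)$ and $\cd(U)$ always refer to this topology.

\section{Flexibility of thin sets}\label{sec:flex}

Theorem \ref{thm:main} is contained in the following relative and quantitative statement.

\begin{theorem}\label{thm:precise}
Let $Z\subset M$ be closed and $\cg=\cd_Z$. If $n\geqslant3$ and $Z=\emptyset$, we also allow $\cg=\ch$. Let $U$ be open, $K$ closed, $g\in\cg(U)$, and assume that $(K\cap U)\setminus Z$ and its image by $g$ are thin. For every $\eps>0$, there is a continuous Hamiltonian isotopy $(h_t)$ with compact support in $U$, which fixes $Z$ pointwise, is generated by a function bounded by $\eps$, and satisfies
$$h_{1|K}=g_{|K},\qquad d(h_t,\id)\leqslant\|g\|+\eps\quad\text{for all }t.$$
\end{theorem}

Before proving it, we derive corollary \ref{cor:examples}.

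\begin{proof}[Proof of corollary \ref{cor:examples}]
(i) Both $Q$ and $\frac12Q$ are nowhere dense in $\C^{n-1}\times\{0\}$. Apply theorem \ref{thm:main} to the flow of the vector field $-(\log2)x$, cut off outside $Q$.

(ii) Two embeddings of a disc of positive codimension in a connected manifold differ by a compactly supported ambient isotopy, and the images are thin by lemma \ref{le:type}.

(iii) Identify a neighbourhood $U$ of $X$ with its normal bundle. Lift the given isotopy to a continuous isotopy $(F_t)$ of fibrewise isometries of this bundle, equal to the identity over the complement of a compact set. Let $\chi:[0,\infty)\to[0,1]$ be continuous with compact support and $\chi(0)=1$. Apply theorem \ref{thm:main} in the manifold $U$, with $K=X$ and $g_t(\nu):=F_{t\chi(|\nu|)}(\nu)$.
\end{proof}

\subsection{Proof of theorem \ref{thm:precise}}

Each step of the construction is provided by the next claim, whose proof is postponed to \S\ref{sec:claim}. Norms are those of $\cg(U)$.

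\begin{claim}\label{cl:step}
Let $K$ be closed with $(K\cap U)\setminus Z$ thin, and let $g\in\cg(U)$ with $\|g\|<\eta$. For every $\delta>0$, there are $g'\in\cg(U)$ and a smooth Hamiltonian $H$ with compact support in $U\setminus Z$ such that
$$g=g'\circ\phi_H^1\ \text{ on }K,\qquad\|g'\|<\delta,\qquad\sup|H|<\delta,\qquad\sup_t d(\phi^t_H,\id)<\eta.$$
\end{claim}

Put $\delta_0:=\|g\|+\eps/2$. We replace $U$ by a relatively compact open subset, which supports a factorization of $g$ of total mesh less than $\delta_0$. Then $\|g\|<\delta_0$ still holds, and it suffices to build $(h_t)$ from Hamiltonians supported in the new set $U$.

By a {\it flow} we mean here a smooth Hamiltonian isotopy $P=(P^t)$ together with its Hamiltonian $H_P$, compactly supported in $U\setminus Z$. Set
$$\Delta(P,R):=\sup_t d(P^t,R^t)+\sup_t d\big((P^t)^{-1},(R^t)^{-1}\big)+\sup|H_P-H_R|.$$
The flow $\Phi P:=(\Phi^t\circ P^t)$ is generated by $H_\Phi+H_P\circ(\Phi^t)^{-1}$. Since $H_P$ and $(P^t)^{-1}$ are uniformly continuous, for fixed $P$ we have
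\begin{equation}\label{eq:cont}
\Delta(\Phi P,P)\to0\quad\text{as}\quad\sup|H_\Phi|+\sup_td(\Phi^t,\id)\to0.
\end{equation}

Let $\iota_j:K\to M$ be the inclusion for $j$ even, and $g_{|K}$ for $j$ odd. We construct flows $P_j$, maps $g_j\in\cg(U)$ and numbers $\delta_j>0$ such that
\begin{equation}\label{eq:ind}
\|g_j\|<\delta_j,\qquad g_j\circ P_j^1\circ\iota_j=P_{j+1}^1\circ\iota_{j+1}.
\end{equation}
We start with $g_0=g$ and with the flow of the zero Hamiltonian for $P_0$ and $P_1$. Suppose that $P_j,P_{j+1},g_j,\delta_j$ are known. By \eqref{eq:cont}, we can choose $\delta_{j+1}\leqslant\min(\delta_j,2^{-j-2}\eps)$ so that
\begin{equation}\label{eq:choice}
\sup|H_\Phi|<\delta_{j+1}\ \text{ and }\ \sup_td(\Phi^t,\id)<\delta_{j+1}\quad\Longrightarrow\quad\Delta(\Phi P_{j+1},P_{j+1})<2^{-j}.
\end{equation}
The closed set $K_j:=P_j^1\circ\iota_j(K)$ meets $U\setminus Z$ in a thin set, since thinness is invariant under symplectic diffeomorphisms. Claim \ref{cl:step}, with $\eta=\delta_j$ and $\delta=\delta_{j+1}$, gives a flow $\Phi_j$ and a map $g'$ such that $g_j=g'\circ\Phi_j^1$ on $K_j$. We put
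$$P_{j+2}:=\Phi_jP_j,\qquad g_{j+1}:=(g')^{-1}.$$
Since $\iota_{j+2}=\iota_j$, \eqref{eq:ind} holds at rank $j+1$.

For $j\geqslant1$, \eqref{eq:choice} at rank $j-1$ applies to $\Phi_j$ and gives $\Delta(P_{j+2},P_j)<2^{1-j}$. So the sequences $(P_{2j})$ and $(P_{2j+1})$ converge uniformly, together with their inverses and their Hamiltonians. Their limits $(A_t)$ and $(B_t)$ are therefore isotopies of homeomorphisms. As $g_j\to\id$ uniformly, \eqref{eq:ind} yields $A_1=B_1\circ g$ on $K$. Hence $h_t:=B_t^{-1}\circ A_t$ satisfies $h_1=g$ on $K$. It is the uniform limit of the flows $(P_{2j+1}^t)^{-1}\circ P_{2j}^t$, which fix $Z$, and whose Hamiltonians
$$(H_{P_{2j}}-H_{P_{2j+1}})\big(t,P_{2j+1}^t(x)\big)$$
converge uniformly and are bounded by $\sum_{j\geqslant1}\delta_j\leqslant\eps/2$. Finally, $d(h_t,\id)\leqslant\sum_{j\geqslant0}\delta_j\leqslant\delta_0+\eps/2$.\qed

\subsection{Proof of claim \ref{cl:step}}\label{sec:claim}

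Write $g=\gamma_m\cdots\gamma_1$ with $\gamma_i\in\cg(V_i)$ and $\sum\mesh V_i<\eta$. There are $\gamma_i'\in\cd(V_i\setminus Z)$ such that
$$\|g\circ(\gamma_m'\cdots\gamma_1')^{-1}\|<\delta/2.$$
For $\cg=\cd_Z$, this follows from lemma \ref{le:dense} and the continuity of the product. For $\cg=\ch$, lemma \ref{le:top}(b) makes $g\circ(\gamma_m'\cdots\gamma_1')^{-1}$ arbitrarily $\cc^0$-small, with support in a fixed compact subset of $U$, and lemma \ref{le:top}(a) applies.

By continuity of the product in $\cd(U\setminus Z)$, there is $\delta'\in(0,\delta/m)$ such that changing each $\gamma_i'$ by less than $\delta'$ changes $\gamma_m'\cdots\gamma_1'$ by less than $\delta/2$. For $i=1,\dots,m$ in turn, apply theorem \ref{thm:approx} to $\gamma_i'$, the open set $V_i\setminus Z$ and the closed set $K_i:=\phi^1_{i-1}\cdots\phi^1_1(K)$. We get $\gamma_i''=\phi_i^1\circ k_i$ at distance less than $\delta'$ from $\gamma_i'$, where $k_i$ fixes $K_i$ pointwise, and $(\phi_i^t)$ is generated by a Hamiltonian bounded by $\delta'$, with compact support in $V_i\setminus Z$.

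Let $H$ be the Hamiltonian of $\phi_m^t\cdots\phi_1^t$ given by the composition formula. It is bounded by $m\delta'<\delta$, and its flow moves points by at most $\sum\mesh V_i<\eta$. On $K$ we have $\phi_H^1=\gamma_m''\cdots\gamma_1''$. So $g':=g\circ(\gamma_m''\cdots\gamma_1'')^{-1}$ has the required properties.\qed

\section{The approximate $h$-principle}\label{sec:approx}

For $U$ open and $K$ closed, let
$$S(K)=S_U(K):=\overline{\Ham(U)\cdot\cd(U\setminus K)}\ \subset\ \cd(U).$$
Apart from the bound on the Hamiltonian, theorem \ref{thm:approx} asserts that $S(K)=\cd(U)$ when $K\cap U$ is thin. We will constantly use three formal properties.
\begin{itemize}
\item[(S1)] $S(K)$ is closed, and invariant under left multiplication by $\Ham(U)$ and right multiplication by $\cd(U\setminus K)$.
\item[(S2)] If $g\in S(K)$ and $g'\in S(g(K))$, then $g'g\in S(K)$.
\item[(S3)] Let $(g_t),(g_t')$ be smooth isotopies with compact support in $U$ which agree on $K$ for all $t$. If $g_1\in S(K)$, then $g_1'\in S(K)$.
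\end{itemize}
The first one is clear. For (S2), write $g'=\lim\phi_jk_j$ with $\phi_j\in\Ham(U)$ and $k_j\in\cd(U\setminus g(K))$. Then $g'g=\lim\phi_j\,g\,(g^{-1}k_jg)$, and (S1) applies. For (S3), note that $g_1^{-1}g_1'\in\cd_K(U)$ is a limit of elements of $\cd(U\setminus K)$ by lemma \ref{le:dense}.

A {\it box} is a Darboux chart of the form $\Omega\times D(2r)$, where $\Omega\subset\C^{n-1}$ is an open ball and $D(2r)=\{|w|<2r\}\subset\C$. Its coordinates are $(z,w)$, with $w=u+iv$, and signs are such that the Hamiltonian vector field of $v$ is $\partial_u$. Near each of its points, a symplectic hypersurface is $\Omega\times\{0\}$ in some box. We fix a smooth compactly supported function $\beta:D(2r)\to[0,1]$ equal to $1$ on $D(r)$.

For a smooth compactly supported function $b:\Omega\to\C$, let $T_b$ be the time-one map of the vector field $\dot z=0$, $\dot w=\beta(w)b(z)$. If $|b|<r$, then $T_b(z,0)=(z,b(z))$. If $b=a$ is moreover real valued, the Hamiltonian vector field of $a(z)v\beta(w)$ is $a(z)\partial_u$ along $\{v=0,|u|<r\}$, so
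\begin{equation}\label{eq:lift}
\phi^t_{av\beta}(z,0)=(z,ta(z))=T_{ta}(z,0),\qquad t\in[0,1].
\end{equation}

\subsection{Isotopies through symplectic hypersurfaces}

In this paragraph, $N$ is a symplectic hypersurface and $K\subset N$ is any compact subset.

\begin{lemma}\label{le:tangent}
Let $(\sigma_t)$ be a smooth isotopy of $N$ with compact support in $N\cap U$, and let $(g_t)$ be a smooth isotopy with compact support in $U$ such that $g_t=\sigma_t$ on $K$ for all $t$. Then $g_1\in S(K)$.
\end{lemma}

\begin{proof}
{\bf Step I: shears.} Consider a box contained in $U$ which meets $N$ along $\Omega\times\{0\}$. Let $\mathbf e\in\C^{n-1}$ be a vector and $\rho:\Omega\to\R$ a smooth compactly supported function with $\partial_{\mathbf e}\rho>-1$. The formulas
$$s_t(z):=z+t^2\rho(z)\mathbf e,\qquad\tilde s_t(z,w):=\big(z+t^2\beta(w)\rho(z)\mathbf e,\,w\big)$$
define compactly supported isotopies of $\Omega$ and of the box. We show that $\tilde s_1\in S(K)$.

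Choose a compactly supported function $\theta$ on $\Omega$ whose Hamiltonian vector field is $\mathbf e$ on the convex hull of $\supp\rho$. Since $s_t$ preserves $\supp\rho$, we have $\phi_\theta^{t^2\rho(z)}(z)=s_t(z)$ for all $z$. Choose $R>\max|\rho|$ and a real function $F$ with compact support in $D(R)$, such that $F(u)=u$ for real $u$ with $|u|\leqslant\max|\rho|$. For $0<\eta<r/R$, put
$$H(z,w):=\eta\rho(z)v\beta(w),\qquad G(z,w):=F(w/\eta)\,\theta(z),\qquad\psi_t:=\phi_G^t\circ\phi_H^t.$$
By \eqref{eq:lift}, $\phi_H^t(z,0)=(z,t\eta\rho(z))$. The flow of $G$ preserves the function $F(w/\eta)$ and the set $\Omega\times D(R\eta)$, and in time $t$ it moves the coordinate $z$ by $\phi_\theta^{tF(w/\eta)}$. Therefore
$$\psi_t(z,0)=\big(s_t(z),b_t(z)\big),\qquad|b_t|<R\eta,$$
where $b_t$ is a smooth family of functions supported in $\supp\theta$, with $b_0=0$. In other words, the isotopies $\psi_t$ and $T_{b_t\circ s_t^{-1}}\circ\tilde s_t$ agree on $N$. As $\psi_1\in\Ham(U)$, (S3) gives
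$$T_{b_1\circ s_1^{-1}}\circ\tilde s_1\in S(K).$$
When $\eta\to0$, the first factor tends to the identity by lemma \ref{le:fields}. Hence $\tilde s_1\in S(K)$.

\smallskip\noindent
{\bf Step II: the general case.} Cover $N\cap U$ by boxes as above. By lemma \ref{le:shears}, $\sigma_t=\sigma_t^m\cdots\sigma_t^1$, where each $(\sigma_t^j)$ has compact support in one of the balls $\Omega$, and has the form $z\mapsto z+\rho_t(z)\mathbf e$ with $\partial_{\mathbf e}\rho_t>-1$. Extend it to $M$ by $\tilde\sigma^j_t(z,w):=(z+\beta(w)\rho_t(z)\mathbf e,w)$ in the box and by the identity elsewhere. These maps preserve $N$, and $\tilde\sigma_1^j\in S(K')$ for every compact $K'\subset N$ by step I. By (S2), $\tilde\sigma_1^m\cdots\tilde\sigma_1^1\in S(K)$, and we conclude by (S3).
\end{proof}

\begin{lemma}\label{le:path}
Let $(g_t)$ be a smooth isotopy with compact support in $U$. If $dg_t(T_xN)$ is a symplectic subspace for all $x\in K$ and $t\in[0,1]$, then $g_1\in S(K)$.
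\end{lemma}

\begin{proof}
Shrinking $N$ around $K$, we may assume that all $N_t:=g_t(N)$ are symplectic. Along $N_t$, split the vector field which generates $(g_t)$ as
$$Y_t=dg_t(\xi_t)+Y_t^\perp,$$
where $\xi_t$ is a vector field on $N$ and $Y_t^\perp$ is $\om$-orthogonal to $TN_t$. Both parts vanish outside the support of the isotopy. Let $\chi$ be a compactly supported function on $N$, equal to $1$ on a compact neighbourhood $P$ of $K$ in $N$. The covector field which is $\om$-dual to $(\chi\circ g_t^{-1})Y_t^\perp$ annihilates $TN_t$ and has compact support in $N_t\cap U$. View it as a fibrewise linear function on a tubular neighbourhood of $N_t$, and cut it off. This gives functions $H_t$ with compact support in $U$, depending smoothly on $t$, whose Hamiltonian vector fields equal $Y_t^\perp$ on $g_t(P)$.

For $a\leqslant t$, let $\phi_{a,t}$ be the flow of $H$ from time $a$ to time $t$, and $\sigma_{a,t}$ that of $-\chi\xi$ on $N$. As long as $\sigma_{a,t}(y)$ remains in $P$, the curve $t\mapsto g_t(\sigma_{a,t}(y))$ has velocity $Y_t^\perp$, so it equals $\phi_{a,t}(g_a(y))$. Since $\chi\xi$ is bounded, there is $\tau>0$, independent of $a$, such that this applies to $y=\sigma_{a,t}^{-1}(x)$ whenever $x\in K$ and $t-a\leqslant\tau$. Thus
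$$\phi_{a,t}^{-1}\circ g_t\circ g_a^{-1}=g_a\circ\sigma_{a,t}^{-1}\circ g_a^{-1}\quad\text{on }g_a(K),\qquad 0\leqslant t-a\leqslant\tau.$$
The right hand side is an isotopy of $N_a$ with compact support in $N_a\cap U$. By lemma \ref{le:tangent} and (S1), $g_tg_a^{-1}\in S(g_a(K))$ for $0\leqslant t-a\leqslant\tau$. Now subdivide $[0,1]$ and use (S2).
\end{proof}

\subsection{Nowhere dense subsets of a symplectic hypersurface}

Call a compact set $E$ {\it elementary} if it is a nowhere dense subset of $\Omega\times\{0\}$ in some box. This class is invariant under symplectic diffeomorphisms, and every thin set is covered by countably many elementary sets.

\begin{proposition}\label{prop:elem}
If $E$ is elementary, then $S_U(E)=\cd(U)$ for every open set $U$.
\end{proposition}

We need the holonomic approximation theorem in its simplest case, that of $1$-jets of real functions.

\begin{thm*}[{\cite[Theorem 3.1.1]{EM02}}]
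Let $A\subset\Omega$ be a compact polyhedron of positive codimension and $\alpha$ a $1$-form on $\Omega$. For every $\delta>0$, there are a diffeomorphism $\kappa$ of $\Omega$ which moves points by less than $\delta$, and a smooth function $a$ on a neighbourhood of $\kappa(A)$, such that $|a|<\delta$ and $|da-\alpha|<\delta$.
\end{thm*}

Fix an almost complex structure $J$ on $M$ compatible with $\om$. The next lemma is the only place where nowhere density is used.

\begin{lemma}\label{le:restore}
Let $E$ be elementary and $C\subset U$ compact. Let $\co$ be an open subset of the bundle of $(2n-2)$-planes tangent to $M$ which contains all $J$-complex hyperplanes. For every $\eps>0$, there are $f\in S(E)$ with $\|f\|<\eps$ and a symplectic hypersurface $N'\supset f(E)$, such that $T_yN'\in\co$ for all $y\in f(E)\cap C$.
\end{lemma}

\begin{proof}
We work in a box associated with $E$, and identify $\Omega$ with $\Omega\times\{0\}$. Choose compact sets $\Lambda_0,\Lambda_1\subset\Omega\cap U$ with $E\cap C\subset\operatorname{int}\Lambda_0$ and $\Lambda_0\subset\operatorname{int}\Lambda_1$, the interiors being taken in $\Omega$. Decreasing $\eps$, we may assume that
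\begin{equation}\label{eq:near}
x\in E,\ d(x,C)<\eps\quad\Longrightarrow\quad x\in\Lambda_0.
\end{equation}
Take $r$ and $\mu>0$ so small that $\Lambda_1\times D(2r)\subset U$, and that $c\times D(2r)$ has diameter less than $\eps/2$ in $M$ whenever $c\subset\Lambda_1$ has Euclidean diameter at most $3\mu$. Let $Q_1,\dots,Q_p\subset\operatorname{int}\Lambda_1$ be closed cubes of a grid, of diameter at most $\mu$, whose union is a neighbourhood of $\Lambda_0$. Put $A:=\bigcup\partial Q_i$.

Let $\Sigma:=\{v=0\}$. The complex hyperplane $T\Sigma\cap JT\Sigma$ is symplectic, so it does not contain the kernel $\R\partial_u$ of $\om_{|\Sigma}$. Along $\Omega$, it therefore has the form $\{dv=0,\ du=\alpha\}$ for a $1$-form $\alpha$ on $\Omega$. For any real function $a$ with $|a|<r$, the graph $N_a:=\{v=0,\ u=a(z)\}$ is a symplectic hypersurface, with tangent planes $\{dv=0,\ du=da\}$. Choose $0<\delta<\min(r,\mu)$ so small that:
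\begin{itemize}
\item[(a)] if $z\in\Lambda_1$, $|a(z)|<\delta$ and $|da(z)-\alpha(z)|<\delta$, the tangent plane of $N_a$ above $z$ is in $\co$;
\item[(b)] if $\supp a\subset\Lambda_1$ and $|a|<\delta$, then $\|T_a\|<\eps/2$ (lemma \ref{le:fields});
\item[(c)] if a diffeomorphism $\kappa$ of $\Omega$ moves points by less than $\delta$, then $\Lambda_0\subset\bigcup\kappa(Q_i)\subset\operatorname{int}\Lambda_1$.
\end{itemize}
Let $\kappa$ and $a$ be given by holonomic approximation. After a cutoff, $a$ is defined on $\Omega$ and supported in $\Lambda_1$. It satisfies $|a|<\delta$ everywhere, and $|da-\alpha|<\delta$ on an open neighbourhood $W$ of $\kappa(A)$.

We now push $E$ into $W$. Since $E$ is closed and nowhere dense, each open cell $c_i:=\kappa(\operatorname{int}Q_i)$ contains a ball disjoint from $E$. The set $c_i\setminus W$ is compact and $c_i$ is diffeomorphic to $\R^{2n-2}$, so some isotopy with compact support in $c_i$ stretches this ball over $c_i\setminus W$. Together, these isotopies form an isotopy $(\sigma_t)$ of $\Omega$, and by (c),
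$$\sigma_1(E\cap\Lambda_0)\subset W\cap\Lambda_1.$$
Multiply its generating vector field by $\beta(w)$. This extends it to an isotopy $(\tilde\sigma_t)$ with compact support in the disjoint union of the sets $c_i\times D(2r)$. So $\|\tilde\sigma_1\|<\eps/2$, and $\tilde\sigma_1\in S(E)$ by lemma \ref{le:tangent}. Moreover $T_a\in S(\sigma_1(E))$ by \eqref{eq:lift} and (S3).

Hence $f:=T_a\circ\tilde\sigma_1$ belongs to $S(E)$, has norm less than $\eps$, and maps $E$ into $N':=N_a$. If $x\in E$ and $f(x)\in C$, then $x\in\Lambda_0$ by \eqref{eq:near}, so $T_{f(x)}N'\in\co$ by (a).
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:elem}]
Let $\Gamma$ be the intersection of the sets $S(E)$ over all elementary $E$. It is stable under composition. Indeed, let $g,g'\in\Gamma$, let $E$ be elementary, and write $g=\lim\phi_jk_j$ with $\phi_j\in\Ham(U)$, $k_j\in\cd(U\setminus E)$. The set $\phi_jk_j(E)=\phi_j(E)$ is elementary, so $g'\phi_jk_j\in S(E)$ by (S2), and $g'g\in S(E)$ in the limit.

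By subdividing time, every element of $\cd(U)$ is a product of time-one maps of isotopies $(\gamma_t)$, supported in a compact set $C\subset U$, and so $\cc^1$-small that each $d\gamma_t$ maps all $J$-complex hyperplanes to symplectic subspaces. It suffices to see that $\gamma_1\in\Gamma$. Let $\co$ be the open set of $(2n-2)$-planes $\Pi$ such that $d\gamma_t(\Pi)$ is symplectic for all $t\in[0,1]$. It contains the complex hyperplanes, and also the symplectic planes based outside $C$. Given $E$ and $\eps$, lemma \ref{le:restore} thus provides $f$ and $N'$ with $T_yN'\in\co$ for {\it all} $y\in f(E)$. By lemma \ref{le:path}, $\gamma_1\in S(f(E))$, so $\gamma_1f\in S(E)$ by (S2). Letting $\eps\to0$, we get $\gamma_1\in S(E)$.
\end{proof}

\subsection{Proof of theorem \ref{thm:approx}}

We pass from elementary sets to thin sets by means of Baire's theorem.

\begin{lemma}\label{le:baire}
Let $R$ be a non-empty thin set which is a relatively closed subset of an open set $U$.
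\begin{itemize}
\item[(a)] There are an open set $B\subset U$ and an elementary set $E$ with $\emptyset\neq R\cap B\subset E$.
\item[(b)] There is a smooth function $H$ with compact support in $U$ which vanishes on $R$, such that $\phi_H^t(R)\not\subset R$ for all small $t>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The space $R$ is locally compact and covered by countably many elementary sets, which are closed. This gives (a). We may take $B$ inside the box of $E$. Let $x\in R\cap B$, and $H:=\chi v$, where $\chi$ has compact support in $B$ and equals $1$ near $x$. Then $H$ vanishes on $R$, and for small $t>0$ the point $\phi_H^t(x)$ lies in $B\cap\{u=t\}$, hence not in $R$.
\end{proof}

The next lemma follows the argument by which Usher shows in \cite{Us14} that nowhere coisotropic submanifolds can be moved with arbitrarily small energy.

\begin{lemma}\label{le:energy}
Let $K$ be closed with $K\cap U$ thin, and $\eps>0$. Every element of $\Ham(U)$ is a product $\phi k$, where $k\in\Ham(U\setminus K)$ and $\phi$ is generated by a Hamiltonian with compact support in $U$, bounded by $\eps$.
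\end{lemma}

\begin{proof}
The infimum of $\sup|H|$ over the generating Hamiltonians with compact support in $U$ is a conjugation invariant pseudo-norm on $\Ham(U)$. The closure $G$ of $\Ham(U\setminus K)$ for this pseudo-norm is a subgroup, and we must show that $G=\Ham(U)$. Let $R$ be the set of points of $U$ which have no open neighbourhood $B\subset U$ with $\Ham(B)\subset G$. It is closed in $U$, contained in $K$, and invariant under $G$. By the fragmentation lemma \cite{Ba78}, the groups $\Ham(B)$, for $B$ in any open cover of an open set $W$, generate $\Ham(W)$. So $\Ham(U\setminus R)\subset G$.

Suppose that $R\neq\emptyset$, and take $H$ as in lemma \ref{le:baire}(b). Since $H$ vanishes on $R$, it is a uniform limit of smooth functions with compact support in $U\setminus R$. Hence $\phi_H^t\in G$ for all $t$, contradicting the invariance of $R$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:approx}]
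By lemma \ref{le:energy}, it suffices to show that $S_U(K)=\cd(U)$. Consider the open sets $W$ such that $U\setminus K\subset W\subset U$ and $\cd(W)\subset S_U(K)$. The set $U\setminus K$ is one of them. So is the union of any chain of them, because supports are compact. Let $W$ be a maximal one, and suppose that $R:=U\setminus W\subset K\cap U$ is not empty. Take $B$ and $E$ from lemma \ref{le:baire}(a), and let $W':=W\cup B$. Then $W'\setminus E\subset W$, so proposition \ref{prop:elem} and (S1) give
$$\cd(W')=S_{W'}(E)\subset\overline{\Ham(U)\cdot\cd(W)}\subset S_U(K).$$
This contradicts the maximality of $W$. Hence $W=U$.
\end{proof}

\section{$\cc^0$-flexibility of smooth submanifolds}\label{sec:sub}

\subsection{Submanifolds of finite type, proof of theorem \ref{thm:generic}}

The {\it type} of a point $x$ of a submanifold $X$ is the least $m\geqslant2$ for which there are smooth functions $f_1,\dots,f_m$ near $x$, vanishing on $X$, with
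$$\{f_1,\{f_2,\dots,\{f_{m-1},f_m\}\dots\}\}(x)\neq0.$$
It is infinite if there is no such $m$. It equals $2$ exactly when $T_xX$ is not coisotropic.

\begin{lemma}\label{le:type}
If $X$ has codimension at least $3$, the set of its points of finite type is thin.
\end{lemma}

\begin{proof}
Let $x$ have type $m$, and write the above bracket as $\{f_1,F\}$. Near $x$, the set $N:=\{f_1=F=0\}$ is a symplectic hypersurface, because $\{f_1,F\}\neq0$. It contains all nearby points of type $m$, because $F$ is a bracket of length $m-1$ (or $F=f_2$ if $m=2$). If $B$ is a small closed ball around $x$, then $X\cap N\cap B$ is compact, and it is nowhere dense in $N$ since $\dim X<\dim N$. For each $m$, countably many such balls cover the points of type $m$.
\end{proof}

The following transversality argument is similar in spirit to the proof of \cite[Theorem 1.1(ii)]{Us14}.

\begin{proof}[Proof of theorem \ref{thm:generic}]
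Consider the embeddings whose image has only points of finite type. Their images are thin, so the last assertion follows from the isotopy extension theorem and theorem \ref{thm:main}. Being of finite type along a compact subset of $X$ is an open condition. Indeed, it is witnessed by finitely many brackets, and nearby embeddings differ by ambient diffeomorphisms which are $\cc^\infty$-close to the identity.

It remains to prove density. Extend the embedding slightly beyond the boundary, and put $k:=\dim X$. We can cover $X$ by finitely many compact pieces, near each of which the image is a graph $q=\xi(p)$, where $p\in\R^k$ and $q\in\R^{2n-k}$ are complementary sets of coordinates in a Darboux chart. This description persists under small perturbations. By openness we may treat the pieces one after the other, so it suffices to show that the graph of a generic map $\xi$ has only points of finite type.

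Let $f_i:=q_i-\xi_i(p)$, and let $(p(t),q(t))$ be the Hamiltonian trajectory of $f_1$ through a point $x$ of the graph. If $\dot p(0)=0$, the non-zero Hamiltonian vector of $f_1$ at $x$ is not tangent to the graph, so $x$ has type $2$. Otherwise, consider
$$b_j:=\frac{d^j}{dt^j}\Big|_{t=0}\big(q_2(t)-\xi_2(p(t))\big),\qquad j=1,\dots,k+1.$$
Up to sign, these are the values at $x$ of the brackets $\{f_1,\dots,\{f_1,f_2\}\dots\}$. They are smooth functions of the $(k+1)$-jet of $\xi$. Fix $x$ and $\xi_1$, hence the trajectory, and let the derivatives of $\xi_2$ vary. Since $\dot p(0)\neq0$, the vector $(b_1,\dots,b_{k+1})$ is a surjective affine function of these derivatives. So the conditions $\dot p(0)\neq0$, $b_1=\dots=b_{k+1}=0$ define a submanifold of codimension $k+1$ in the jet space. By Thom's transversality theorem, the jets of a generic $\xi$ avoid it.
\end{proof}

\subsection{Proof of theorem \ref{thm:criterion}}

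Suppose that $X$ has codimension at most $2$, or contains a Lagrangian disc $L$. Put $Y=X$ in the first case and $Y=L$ in the second. By the rigidity theorem, an embedding $u$ of $X$ which extends to a symplectic homeomorphism satisfies $u_{|Y}^*\om=\om_{|Y}$. This condition is closed. Since $\dim Y\geqslant2$, it fails for some embedding isotopic to the inclusion. So $X$ is not $\cc^0$-flexible.

Suppose now that $X$ has codimension at least $3$ and contains no Lagrangian disc. By theorems \ref{thm:main} and \ref{thm:generic}, it is enough to show that $X$ is thin. Recall that every coisotropic submanifold contains Lagrangian discs. So if $\om_{|X}$ has constant rank, $X$ is nowhere coisotropic, and lemma \ref{le:type} applies.

In the analytic case, we prove by induction on the dimension that an analytic submanifold $Y$ without boundary, of codimension at least $3$ and containing no Lagrangian disc, is thin. This applies to the interior and to the boundary of $X$. The statement is local, so we may assume that $Y$ is connected, has global analytic coordinates, and is cut out by independent analytic functions $f_i$. As $Y$ is not coisotropic, some function $b:=\{f_i,f_j\}_{|Y}$ does not vanish identically. The set $\{b\neq0\}$ is thin by lemma \ref{le:type}. Each zero of $b$ has finite order, so $\{b=0\}$ is covered by the countably many analytic hypersurfaces
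$$\{\partial^\nu b=0,\ d(\partial^\nu b)\neq0\}\subset Y,$$
where $\nu$ runs over the multi-indices. These are thin by induction.\qed

\subsection{A smooth counterexample}

\begin{proposition}\label{prop:example}
There is a smoothly embedded closed $5$-disc $X\subset\C^4$ which contains no smooth Lagrangian disc and is not $\cc^0$-flexible.
\end{proposition}

\begin{proof}
Let $\lambda:\R\to\R$ be continuous and nowhere differentiable, with $\lambda(0)=0$, and let $b$ be a smooth function on $\R^2$ whose zero set is the graph $\Gamma$ of $\lambda$. The set
$$\{y_1=0,\quad y_2=x_1b(x_4,y_4),\quad y_3=0\}$$
is a graph over the coordinates $(x_1,x_2,x_3,x_4,y_4)$. Let $X$ be its part above the closed unit ball. Since $\{y_1,y_2-x_1b\}=\pm b$, the tangent space of $X$ can be coisotropic only where $(x_4,y_4)\in\Gamma$. A Lagrangian disc in $X$ would therefore project into $\Gamma$. The differential of this projection would not vanish, since its kernel in $TX$ has dimension $3$. So $\Gamma$ would contain a regular smooth arc, and $\lambda$ would be smooth on some interval. This is absurd.

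Suppose that $X$ is $\cc^0$-flexible. By theorem \ref{thm:generic}, $h(X)$ is then thin for some symplectic homeomorphism $h$. The map $s$ which adds $\lambda(x_4)$ to $y_4$ is a symplectic homeomorphism, and it sends a neighbourhood of $0$ in the Lagrangian plane $\R^4=\{y=0\}$ into $X$. Put $\psi:=h\circ s$. For a small neighbourhood $U$ of $\psi(0)$, the set $R:=\psi(\R^4)\cap U$ is thin. Let $H$ be given by lemma \ref{le:baire}(b). Then $\psi^{-1}\circ\phi_H^t\circ\psi$ is a continuous Hamiltonian isotopy which does not preserve $\R^4$, although its Hamiltonian $H\circ\psi$ vanishes on $\R^4$. But by \cite[Theorem 3]{HLS15}, a continuous Hamiltonian isotopy preserves every connected, properly embedded coisotropic submanifold on which its Hamiltonian vanishes.
\end{proof}

\section{The relative Eliashberg-Gromov problem for arbitrary submanifolds}\label{sec:EG}

\begin{proof}[Proof of theorem \ref{thm:EG}]
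That (ii) implies (i) is the rigidity theorem, the case $\dim X\leqslant1$ being trivial. Assume that (ii) fails. Then $2\leqslant\dim X\leqslant2n-3$, and some tangent space $T_xX$ is not coisotropic. Choose an open neighbourhood $U$ of $x$ such that $X\cap U$ is closed in $U$ and nowhere coisotropic. Choose functions $p,q$ with $dp\wedge dq\neq0$ on $T_xX$, and a vector field $Y$ with compact support in $U$ such that $\om(Y,\cdot)=p\,dq$ near $x$. Its flow $(g_t)$ satisfies $\frac d{dt}\big|_{t=0}g_t^*\om=dp\wedge dq$ at $x$. So for small $\tau>0$, we have $g_\tau^*\om\neq\om$ on $T_xX$, while $g_\tau(X\cap U)$ is still nowhere coisotropic. By lemma \ref{le:type}, theorem \ref{thm:main} applies in the manifold $U$ to $K=X\cap U$. Extended by the identity, the resulting Hamiltonian homeomorphism agrees with $g_\tau$ on $X$. Hence (i) fails.
\end{proof}

\appendix
\section{Lemmata on fragmentation}\label{sec:app}

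We use twice the following remark. For every $\eps>0$, an open set $U\subset M$ is a union of open sets $V_0,\dots,V_{2n}$ with $\sum\mesh V_i<\eps$. Indeed, take a fine triangulation of $U$, and let $V_i$ be the disjoint union of the open stars, in the barycentric subdivision, of the barycentres of the $i$-simplices.

\begin{lemma}\label{le:fields}
Let $Y^j_t$ and $Y_t$ be smooth time-dependent vector fields, supported in a fixed compact set $C\subset U$ and vanishing on $Z$. If $Y^j\to Y$ uniformly, the time-one maps converge in $\cd_Z(U)$.
\end{lemma}

\begin{proof}
If $g_t^j$ and $g_t$ are the flows, $g_t^{-1}g_t^j$ is generated by $g_t^*(Y_t^j-Y_t)$, which tends to $0$ uniformly. So it suffices to show that, given $\eps$, the time-one map $g$ of such a field $Y$ has norm less than $\eps$ as soon as $\sup|Y|$ is small enough.

Take $V_0,\dots,V_{2n}$ as above, and functions $\chi_i\geqslant0$ with compact support in $V_i$ and sum $1$ on $C$. Let $\delta>0$ be such that the closed $\delta$-neighbourhood of $\supp\chi_i$ is a compact subset of $V_i$, and assume that $|Y|\leqslant\delta$. Let $f_i^t$ be the flow of $(\chi_0+\dots+\chi_i)Y_t$, and $f_{-1}^t=\id$. These flows move points by at most $\delta$. The isotopy $\gamma_i^t:=(f_{i-1}^t)^{-1}f_i^t$ is generated by $(f_{i-1}^t)^*(\chi_iY_t)$, so it has compact support in $V_i$ and fixes $Z$. Since $g=\gamma_0^1\cdots\gamma_{2n}^1$, we get $\|g\|<\eps$.
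\end{proof}

\begin{lemma}\label{le:dense}
The group $\cd(U\setminus Z)$ is dense in $\cd_Z(U)$.
\end{lemma}

\begin{proof}
The generating field $Y_t$ of an isotopy which fixes $Z$ vanishes on $Z$. Let $\chi_j:M\to[0,1]$ be smooth, zero near $Z$, and equal to $1$ outside the $\frac1j$-neighbourhood of $Z$. Then $\chi_jY\to Y$ uniformly, and lemma \ref{le:fields} applies.
\end{proof}

\begin{lemma}\label{le:shears}
Let $N$ be a manifold covered by a given family of coordinate balls. Every compactly supported smooth isotopy $(\sigma_t)$ of $N$ is a finite product, for all $t$, of smooth isotopies each of which has compact support in one of the balls and has the form $z\mapsto z+\rho_t(z)\mathbf e$, with $\mathbf e$ a coordinate vector and $\partial_{\mathbf e}\rho_t>-1$.
\end{lemma}

\begin{proof}
The isotopy $(\sigma_t)$ is the product of the isotopies $t\mapsto\sigma_{jt/l}\circ\sigma_{(j-1)t/l}^{-1}$, $1\leqslant j\leqslant l$, whose generating fields tend to $0$ in $\cc^\infty$ as $l\to\infty$. Decompose each of them as in the proof of lemma \ref{le:fields}, using a fixed partition of unity subordinate to finitely many of the balls. We are reduced to an isotopy $(\sigma_t)$ which is supported in one ball and is as $\cc^1$-small as we wish. Let $\pi_t^i$ be the map whose first $i$ real coordinates are those of $\sigma_t$, and whose other coordinates are those of the identity. It is $\cc^1$-close to the identity and equal to it outside the support of $\sigma_t$, so it is a diffeomorphism. Each $\pi_t^i\circ(\pi_t^{i-1})^{-1}$ changes only the $i$-th coordinate, and their product is $\sigma_t$.
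\end{proof}

The last lemma is needed only for isotopies of homeomorphisms. It relies on two classical theorems.
\begin{itemize}
\item[(EK)] If a compact set $C$ is covered by open sets $V_0,\dots,V_m$, every homeomorphism supported in $C$ and sufficiently $\cc^0$-close to the identity is a product $\gamma_0\cdots\gamma_m$ with $\gamma_i\in\ch(V_i)$ \cite[Theorem 5.1 and proof of Corollary 1.3]{EK71}.
\item[(MCB)] If $B$ is a Euclidean ball of dimension at least $5$, every element of $\ch(B)$ is a uniform limit of compactly supported diffeomorphisms of $B$ (Munkres, Connell, Bing; see \cite[Lemma 2]{Mu14}).
\end{itemize}

\begin{lemma}\label{le:top}
\begin{itemize}
\item[(a)] Let $C\subset U$ be compact and $\eps>0$. A homeomorphism supported in $C$ and sufficiently $\cc^0$-close to the identity lies in $\ch(U)$ and has norm less than $\eps$ there.
\item[(b)] Let $n\geqslant3$. Every $\gamma\in\ch(V)$ is a uniform limit of elements of $\cd(V')$, for some open set $V'\Subset V$.
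\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply (EK) to the sets $V_0,\dots,V_{2n}$ above. For (b), subdivide the isotopy and apply (EK) to a finite cover of its support by coordinate balls $B\Subset V$. We are reduced to approximating an element of $\ch(B)$ by elements of $\cd(B)$. By (MCB), it is enough to approximate a compactly supported diffeomorphism $f$ of $B$. Let $c\in\cd(B)$ map the support of $f$ into a very small ball. Then $f\circ(cf^{-1}c^{-1})$ is uniformly close to $f$, and it equals $(fcf^{-1})\circ c^{-1}\in\cd(B)$.
\end{proof}

\end{document}
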